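\documentclass[12pt]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{{\sf E}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\one}{{\bf 1}}
\newcommand{\rar}{\leftrightarrow}
\newcommand{\nrar}{\nleftrightarrow}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\mn}{\medskip\noindent}

\begin{document}

\title{Localized Interfaces for the Potts Model in Four and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the $q$-state Potts model on $\Z^d$, with one colour imposed on the
upper half of the boundary of a box and another on the lower half.
For $d\geq 3$ and low temperature, the resulting interface is known to stay
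near the equator, giving Gibbs measures that are not translation invariant.
We prove that for $d\geq 4$ and every integer $q\geq 2$ such measures exist
at every temperature below the critical one. This was recently shown for
$q=2$ by Jiang and Lang. The monotonicity that we need for $q\geq 3$ comes from
the conditional positive association theorem of van den Berg,
H\"aggstr\"om and Kahn.

We also treat the critical point when the transition is discontinuous, and
conclude that for $d\geq 4$, at any temperature, the model has either one
extremal Gibbs measure or infinitely many.
\end{abstract}

\section{Introduction and results for the Potts model}\label{Intro}

Our subject is the interface between two ordered phases of the Potts model.
If this interface remains at bounded height as the system grows, the limiting
Gibbs measure is not translation invariant. Otherwise the interface is called
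{\em rough}. In three dimensions it is expected to be rough on an interval of
temperatures just below the critical one. We show that in higher dimensions
there are localized interfaces all the way up to the critical temperature.

The results are stated in this section. Section~\ref{Two} compares boundary
conditions that use two colours and applies the comparison to slabs.
Section~\ref{Lay} constructs and studies a class of Gibbs measures with
monotone profiles, and Section~\ref{Pf} completes the proofs.

The idea is as follows. Reflection positivity in the horizontal directions
suggests that the magnetization, summed over $n$ consecutive sites of a vertical
line, has variance $O(n)$. An interface that is as likely to pass above these
sites as below them would give variance of order $n^2$. There are three gaps in
this reasoning. Reflection positivity says nothing about the mean height of the
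interface. The interface might stick to the top or bottom of the system.
And the system might avoid both ordered phases near the equator.
We close the first two gaps with the theorem of van den Berg, H\"aggstr\"om and
Kahn \cite{BHK} on clusters conditioned not to meet, and the third with an
entropy argument.

\bigskip
Fix integers $d\geq2$ and $q\geq 2$, and put $D=d-1$. We write sites of $\Z^d$ as
$x=(y,z)$, where $y\in\Z^D$ and $z\in\Z$ is the {\em height}. The Potts model at
inverse temperature $\beta>0$ gives a colouring $\si$ with values in
$\{1,\ldots,q\}$ the weight
$$
\exp\Big(\beta\sum_{x\sim x'}\one\{\si_x=\si_{x'}\}\Big),
$$
the sum being over nearest-neighbour edges. Gibbs measures are meant in the DLR
sense, and ``ergodic'' means invariant and ergodic under the translations of
$\Z^d$.

Let $\theta^0(\beta)$ and $\theta^1(\beta)$ be the probabilities that the origin
is in an infinite cluster under the free and wired random-cluster measures with
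parameters $p=1-e^{-\beta}$ and $q$. We use the following standard facts
(see \cite{ACCN} and \cite[Chapters 4 and 5]{Gri}). The Gibbs measure is unique
iff $\theta^1(\beta)=0$. There is a $\beta_c\in(0,\infty)$ such that both
functions vanish for $\beta<\beta_c$ and are positive for $\beta>\beta_c$.
Finally, $\theta^1(\beta)\leq\theta^0(\beta')$ whenever $\beta<\beta'$.

Let $P_{L,N}$ be the Potts measure on
$[-L,L]^D\times\{1-N,\ldots,N\}$ with the {\em Dobrushin boundary condition}:
outside the box, $\si_{(y,z)}=1$ if $z\geq1$ and $\si_{(y,z)}=2$ if $z\leq0$.

\medskip
For the Ising model ($q=2$) in $d\geq3$, Dobrushin \cite{Dob} showed that this
boundary condition breaks translation invariance when $\beta$ is large. Van
Beijeren \cite{Bei} extended the range to the critical point of dimension $d-1$.
Very recently Jiang and Lang \cite{JL} reached all $\beta>\beta_c$ for $d\geq4$.

For general $q$, Gielis and Grimmett \cite{GG} proved the analogue of Dobrushin's
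theorem for large $\beta$. They singled out as a major open question whether
such results hold throughout the range $\beta>\beta_c$, expecting the answer to
depend on $q$ and $d$. At $\beta_c$ itself, rigid order--disorder interfaces are
known for large $q$ \cite{MMRS,CK}.

Our main result gives non-translation-invariant measures in the whole range, for
all Potts models with $d\geq4$. For $\theta\in[0,1]$ and a colour $c$, let
$\pi_{\theta,c}$ be the distribution
$$
\pi_{\theta,c}(c')=\frac{1-\theta}{q}+\theta\,\one\{c'=c\},\qquad 1\leq c'\leq q .
$$
This is the law of a spin in an ordered phase of colour $c$ with magnetization
$\theta$.

\begin{thm}\label{main}
Let $d\geq4$, $q\geq2$ and $\beta>\beta_c$. There is a function $L_0$ with the
following property. If $N_k\to\infty$, $L_k\geq L_0(N_k)$ and
$P_{L_k,N_k}\to\mu$ weakly, then $\mu$ is a Gibbs measure, and there is a
$\theta\geq\theta^0(\beta)>0$ such that the law of $\si_{(y,z)}$ under $\mu$
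tends to
$$
\pi_{\theta,1}\ \mbox{ as } z\to+\infty
\qquad\mbox{and to}\qquad
\pi_{\theta,2}\ \mbox{ as } z\to-\infty,
$$
uniformly in $y$. In particular $\mu$ is not translation invariant.
\end{thm}

\noindent
Such limits $\mu$ exist by compactness.

\mn
{\bf Remarks}

1. The new cases are $q\geq3$. The boxes in Theorem~\ref{main} are much wider than
they are tall. We do not prove the statement for cubes, which \cite{JL} does
treat when $q=2$, and we obtain no rate of convergence in $z$.

2. The measure studied in \cite{GG} is the random-cluster measure conditioned on
the absence of open paths between the two halves of the boundary. For $q\geq3$,
the probability under this measure that $x$ is joined to the upper half is
$P_{L,N}(\si_x=1)-P_{L,N}(\si_x=3)$, and similarly for the lower half with colour
$2$. So Theorem~\ref{main} says that, in the limit, a site far above the equator is
joined to the upper half with probability close to $\theta$, and to the lower half
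with probability close to $0$.

3. Several ingredients have precedents. Localization at all temperatures for
solid-on-solid surfaces of dimension at least three goes back to Bricmont,
Fontaine and Lebowitz \cite{BFL}. Reflection positivity was applied to Dobrushin
interfaces by Shlosman and Vignaud \cite{SV}. The first step of
Lemma~\ref{generic} adapts an argument of Lebowitz and Martin-L\"of \cite{LM}.
Monotonicity properties related to Lemma~\ref{comp} hold for the fuzzy Potts model
\cite{Hag}.

\bigskip
The Potts transition can be discontinuous, meaning that $\theta^1(\beta_c)>0$.
This happens, for example, when $q$ is large \cite[Section 7.5]{Gri}. In that case
the method also says something at $\beta_c$.

\begin{thm}\label{crit}
Let $d\geq4$ and $q\geq2$, and suppose $\theta^1(\beta_c)>0$. Then at
$\beta=\beta_c$ at least one of the following holds.

\mn
{\rm (a)} There is a Gibbs measure $\nu$ for which
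$\nu(\si_{(0,z)}=1)-\nu(\si_{(0,z)}=2)$ is a nonconstant monotone function of $z$.

\mn
{\rm (b)} For every $\lambda\in(0,\theta^1(\beta_c))$ there is an ergodic Gibbs
measure under which $\si_0$ has law $\pi_{\lambda,1}$.
\end{thm}

\noindent
We believe that (b) never occurs, but cannot exclude it. Either alternative is
enough for the next statement.

\begin{cor}\label{count}
For $d\geq4$, $q\geq2$ and every $\beta>0$, the number of extremal Gibbs measures
is either $1$ or infinite.
\end{cor}

\noindent
By contrast, for $d=2$ and $\beta>\beta_c$ there are exactly $q$ of them
\cite{CDIV}.

\section{Boundary conditions with two colours}\label{Two}

\subsection{Definitions and a comparison lemma}

Let $H$ be a finite graph with couplings $J_e>0$, and let $S$ and $T$ be disjoint
nonempty sets of vertices. Write $P_{S,T}$ for the Potts measure on $H$, with
weight $\exp(\sum_{e=xx'}J_e\one\{\si_x=\si_{x'}\})$, conditioned on
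$\si\equiv1$ on $S$ and $\si\equiv2$ on $T$.

Given $\si$, open each edge $e$ whose ends have the same colour with probability
$p_e=1-e^{-J_e}$, independently, and leave the other edges closed. This is the
Edwards--Sokal coupling \cite[Section 1.4]{Gri}. The law $\varphi_{S,T}$ of the
resulting configuration $\om$ is the random-cluster measure with parameters
$(p_e)$ and $q$ on the graph obtained by identifying $S$ to one vertex and $T$ to
another, conditioned on $\{S\nrar T\}$. Given $\om$, the clusters that miss
$S\cup T$ have independent uniform colours. Thus the conditional probability that
$\si_x=1$ is
\begin{equation}\label{u}
u_x(\om)=\frac1q+\Big(1-\frac1q\Big)\one\{x\rar S\}-\frac1q\,\one\{x\rar T\}.
\end{equation}
For colour $2$, interchange $S$ and $T$. Adding the two formulas gives
\begin{equation}\label{twoq}
P_{S,T}(\si_x\in\{1,2\})\geq 2/q .
\end{equation}

The function $u_x$ is not monotone in $\om$, but it is increasing in the cluster
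of $S$ and decreasing in that of $T$. The following theorem applies to exactly
such functions.

\begin{thm}[{\cite[Theorem 2.1]{BHK}}]\label{bhk}
Consider a random-cluster measure with $q\geq1$ on a finite graph. Let $C_s$ and
$C_t$ be the open clusters of two distinct vertices $s$ and $t$. If $f$ and $g$
are functions of $(C_s,C_t)$, both increasing in $C_s$ and decreasing in $C_t$,
then, conditionally on $\{s\nrar t\}$, we have $\E fg\geq\E f\,\E g$.
\end{thm}

For two measures on colourings, write $P\preceq P'$ if for every finite set $A$,
$$
P(\si_A\equiv1)\leq P'(\si_A\equiv1)
\qquad\mbox{and}\qquad
P(\si_A\equiv2)\geq P'(\si_A\equiv2).
$$
This relation is transitive, and is preserved by mixtures and weak limits.

\begin{lem}\label{comp}
Let $P=P_{S,T}$ and $P'=P_{S',T'}$, where $S\subseteq S'$ and $T\supseteq T'$.
Then $P\preceq P'$, and for every vertex $x$,
\begin{equation}\label{12}
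0\leq P(\si_x=2)-P'(\si_x=2)\leq(q-1)\big(P'(\si_x=1)-P(\si_x=1)\big).
\end{equation}
\end{lem}

\begin{proof}
We first show that
$$
a:=\varphi_{S',T'}(x\rar S')-\varphi_{S,T}(x\rar S)
\quad\mbox{and}\quad
b:=\varphi_{S,T}(x\rar T)-\varphi_{S',T'}(x\rar T')
$$
are nonnegative. We can pass from $(S,T)$ to $(S,T')$ and then to $(S',T')$ one
vertex at a time. By the symmetry between the two colours, it is therefore enough
to consider $S'=S\cup\{v\}$ and $T'=T$. Then $P'$ is $P$ conditioned on
$\{\si_v=1\}$, so $\varphi_{S',T}$ has density $u_v/\E u_v$ with respect to
$\varphi_{S,T}$. By Theorem~\ref{bhk}, $u_v$ is positively correlated with
$\one\{x\rar S\}$ and negatively correlated with $\one\{x\rar T\}$. Since
$\{x\rar S\}\subseteq\{x\rar S'\}$, this gives $a,b\geq0$.

By \eqref{u},
\begin{align*}
P'(\si_x=1)-P(\si_x=1)&=(1-1/q)a+b/q,\\
P(\si_x=2)-P'(\si_x=2)&=a/q+(1-1/q)b .
\end{align*}
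This proves \eqref{12}, and also the inequalities defining $P\preceq P'$ when
$|A|=1$.

Now let $A=\{x_1,\ldots,x_n\}$. If $A$ meets $T$, then $P(\si_A\equiv1)=0$.
Otherwise
$$
P(\si_A\equiv1)=\prod_{i=1}^nP_{S\cup\{x_1,\ldots,x_{i-1}\},T}(\si_{x_i}=1),
$$
and no factor decreases when $(S,T)$ is replaced by $(S',T')$. The inequality for
colour $2$ follows by symmetry.
\end{proof}

\subsection{Slabs}

Let $I=\{i,\ldots,j\}$ be an interval of heights, let $t\in[0,1]$, and put
$B_L=[-L,L]^D\times I$. Give coupling $\beta+t$ to the edges between heights $j$
and $j+1$, and coupling $\beta$ to all other edges. Let $P^+_{L,I,t}$ be the Potts
measure on $B_L$ with colour $1$ at heights above $j$, colour $2$ at heights below
$i$, and colour $1$ on $(\Z^D\times I)\setminus B_L$. Define $P^-_{L,I,t}$ in the
same way, but with colour $2$ on this last set.

By Lemma~\ref{comp} we have $P^-_{L,I,t}\preceq P^+_{L,I,t}$. Moreover, in the
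order $\preceq$, the first measure increases with the box and the second
decreases. So the limits
$$
\rho^\pm_c(z;I,t)=\lim_{L\to\infty}P^\pm_{L,I,t}(\si_{(y,z)}=c),
\qquad c\in\{1,2\},\ z\in I,
$$
exist. They do not depend on $y$, since a horizontal translate of a large box lies
between two large centred boxes.

\begin{lem}\label{generic}
Fix $I$. For almost every $t\in[0,1]$ we have
$\rho_c^+(z;I,t)=\rho_c^-(z;I,t)$ for all $z\in I$ and $c\in\{1,2\}$.
\end{lem}

\begin{proof}
We prove this for the top layer, and then show that equality spreads from a site
to its neighbours.

Let $Z_L^\pm(t)$ be the partition functions, formed from the edges that meet
$B_L$. Only lateral edges distinguish them, so
$$
|\log Z_L^+(t)-\log Z_L^-(t)|=O(L^{D-1}),
$$
uniformly in $t$. The derivative of $\log Z_L^\pm$ is the expected number of sites
of colour $1$ in the top layer of $B_L$. By monotonicity in $L$, each site of that
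layer contributes at least
$$
\delta(t):=\rho_1^+(j;I,t)-\rho_1^-(j;I,t)\geq0
$$
to the difference of the two derivatives. Hence
$(2L+1)^D\int_0^1\delta(t)\,dt=O(L^{D-1})$, and so $\delta(t)=0$ for almost every
$t$. Fix such a $t$. By \eqref{12} we also have
$\rho_2^+(j;I,t)=\rho_2^-(j;I,t)$.

Let $P^\pm$ be subsequential limits of $P^\pm_{L,I,t}$. Call $v\in\Z^D\times I$
{\em settled} if $P^+(\si_v=c)=P^-(\si_v=c)$ for $c=1,2$. All sites of height $j$
are settled. It remains to show that if $v$ is settled, then so is any neighbour
$x$ of $v$ in $\Z^D\times I$.

Define $Q_L^\pm$ like $P^\pm_{L,I,t}$, but on the graph with $v$ deleted, and pass
to further subsequences along which $Q_L^\pm\to Q^\pm$. By Lemma~\ref{comp},
$Q^-\preceq Q^+$. Let $U$ be the set of neighbours of $v$, and for a colour $c$ put
\begin{equation}\label{F}
F_c=\exp\Big(\sum_{w\in U}J_{vw}\one\{\si_w=c\}\Big)
=\sum_{A\subseteq U}\gamma_A\one\{\si_A\equiv c\},
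\end{equation}
where $\gamma_A=\prod_{w\in A}(e^{J_{vw}}-1)>0$. For any local event ${\cal A}$
not depending on $\si_v$,
\begin{equation}\label{cav}
P^\pm(\si_v=c,\ {\cal A})
=\frac{Q^\pm(F_c\one_{\cal A})}{Q^\pm(F_1+\cdots+F_q)}.
\end{equation}
Since $v$ is settled, it follows that
$$
\frac{Q^+(F_1)}{Q^+(F_2)}=\frac{Q^-(F_1)}{Q^-(F_2)} .
$$
By \eqref{F}, $Q^+(F_1)\geq Q^-(F_1)$ and $Q^+(F_2)\leq Q^-(F_2)$, and these
inequalities hold term by term. So they are equalities term by term:
$$
Q^+(\si_A\equiv c)=Q^-(\si_A\equiv c)
\qquad\mbox{for all }A\subseteq U,\ c\in\{1,2\}.
$$
As $x\in U$, \eqref{F} and \eqref{cav} now show that
$P^\pm(\si_x=c\mid\si_v=c)$ does not depend on the sign, for $c=1,2$. Since $v$ is
settled, neither does $P^\pm(\si_x=\si_v=c)$. But
$$
P^\pm(\si_x=\si_v=c)=P^\pm(\si_x=c)\,P^\pm(\si_v=c\mid\si_x=c),
$$
and both factors are positive. Conditioning on $\{\si_x=c\}$ amounts to adding $x$
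to $S$ or to $T$. So by Lemma~\ref{comp}, when $c=1$ both factors are at least as
large for $+$ as for $-$, and when $c=2$ both are at most as large. Hence the
factors are equal for the two signs, and $x$ is settled.
\end{proof}

For each $N$, let $I_N=\{1-N,\ldots,N\}$ and fix a value $t_N$ for which the
conclusion of Lemma~\ref{generic} holds with $I=I_N$. Write $\rho_c^N(z)$ for the
common value of $\rho_c^\pm(z;I_N,t_N)$. The next lemma says that the extra
coupling $t_N$ moves the profile by at most one layer.

\begin{lem}\label{sand}
On $I_N$, the function $\rho_1^N$ is nondecreasing and $\rho_2^N$ is
nonincreasing. There is an $L_0(N)\geq N$ such that for $L\geq L_0(N)$,
$y\in[-N,N]^D$ and $2-N\leq z\leq N$,
\begin{align*}
\rho_1^N(z-1)-1/N&\leq P_{L,N}(\si_{(y,z)}=1)\leq\rho_1^N(z)+1/N,\\
\rho_2^N(z)-1/N&\leq P_{L,N}(\si_{(y,z)}=2)\leq\rho_2^N(z-1)+1/N.
\end{align*}
\end{lem}

\begin{proof}
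Write $I=I_N$ and $t=t_N$. The extra coupling multiplies the weight by
$$
\prod_x\big(1+(e^t-1)\one\{\si_x=1\}\big),
$$
where $x$ runs over the top layer of $B_L$. Expanding the product shows that
$P^\pm_{L,I,t}$ is a mixture of the measures obtained from $P^\pm_{L,I,0}$ by
adding a subset of that layer to $S$. Lemma~\ref{comp} therefore gives
$$
P^+_{L,I,0}\preceq P^+_{L,I,t}
\qquad\mbox{and}\qquad
P^-_{L,I,t}\preceq P^-_{L,I-1,0}.
$$
For the second relation, note that replacing $I$ by $I-1$ puts the whole of layer
$N$ into $S$ and only removes sites from $T$. Now $P^-_{L,I-1,0}$ is
$P^-_{L,I,0}$ translated down by one step. Letting $L\to\infty$, we get
$$
\rho_1^N(z-1)\leq\rho_1^-(z;I,0)\leq\rho_1^+(z;I,0)\leq\rho_1^N(z),
$$
and the reverse inequalities for colour $2$. The lemma follows, because
$P^-_{L,I,0}\preceq P_{L,N}\preceq P^+_{L,I,0}$ and only finitely many sites are
involved.
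\end{proof}

\section{Layered Gibbs measures}\label{Lay}

\subsection{Construction from the infrared bound}

From now on $d\geq4$. Then $D\geq3$, so that
$$
G:=\int_{[-\pi,\pi]^D}\frac{1}{\varepsilon(k)}\,\frac{dk}{(2\pi)^D}<\infty,
\qquad\mbox{where }\ \varepsilon(k)=\sum_{l=1}^D(1-\cos k_l).
$$
Put $s_x=\one\{\si_x=1\}-\one\{\si_x=2\}$. For a measure $\nu$ that is invariant
under horizontal translations, write
$$
\rho_c(z)=\nu(\si_{(0,z)}=c),\qquad m(z)=\rho_1(z)-\rho_2(z).
$$
Call a Gibbs measure $\nu$ at inverse temperature $\beta$ {\em layered} if

\mn
(i) it is invariant under horizontal translations;

\mn
(ii) $\rho_1$ is nondecreasing, $\rho_2$ is nonincreasing, and
$\rho_1+\rho_2\geq2/q$; and

\mn
(iii) for every finite interval $W\subset\Z$,
$$
\Var_\nu\Big(\sum_{z\in W}s_{(0,z)}\Big)\leq\frac{G}{\beta}\,|W| .
$$

\noindent
A vertical translate of a layered measure is layered. So is a weak limit of
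layered measures whose inverse temperatures converge to a positive limit.

\begin{lem}\label{exist}
Every sequence $N_k\to\infty$ has a subsequence along which
$\rho_c^{N_k}(z)\to\rho_c(z)$ for all $z\in\Z$ and $c\in\{1,2\}$, where $\rho_1$
and $\rho_2$ are the profiles of a layered measure.
\end{lem}

We use the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}, in the
following form. Let ${\mathbb T}=(\Z/2L\Z)^D$, and let
$(\Phi_y)_{y\in{\mathbb T}}$ be $\R^n$-valued spins with law proportional to
$$
\exp\Big(\beta\sum_{y\sim y'}\Phi_y\cdot\Phi_{y'}\Big)\prod_y\alpha(d\Phi_y),
$$
where $\alpha$ is any nonzero finite measure with compact support. Then for
$w\in\R^n$ and every nonzero $k$ in the dual torus,
\begin{equation}\label{IR}
\E\Big|\,|{\mathbb T}|^{-1/2}\sum_ye^{ik\cdot y}\,w\cdot\Phi_y\Big|^2
\leq\frac{|w|^2}{2\beta\,\varepsilon(k)} .
\end{equation}
It is important that no symmetry of $\alpha$ is required, and that the bound does
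not depend on $n$.

\begin{proof}[Proof of Lemma~\ref{exist}]
Fix $N$, and write $I=I_N$ and $t=t_N$. Let $P_L^{\rm per}$ be the Potts measure on
${\mathbb T}\times I$ with colour $1$ above, colour $2$ below, and the same
couplings as in $P^\pm_{L,I,t}$. Regard a whole column as one spin,
$$
\Phi_y=\big(\one\{\si_{(y,z)}=c\}\big)_{z\in I,\ 1\leq c\leq q}.
$$
Then $\Phi_y\cdot\Phi_{y'}$ counts the heights at which the two columns agree. All
vertical interactions, including those with the top and bottom, can be absorbed
into $\alpha$. So \eqref{IR} applies.

Let $W\subseteq I$ be an interval and put $X_y=\sum_{z\in W}s_{(y,z)}$. Then
$X_y=w\cdot\Phi_y$ for a vector $w$ with $|w|^2=2|W|$. Let $\bar X$ be the average
of $X_y$ over ${\mathbb T}$. Translation invariance, Parseval's identity and
\eqref{IR} give
\begin{equation}\label{pars}
\Var(X_0)\leq\Var(\bar X)
+\frac{|W|}{\beta}\cdot\frac1{|{\mathbb T}|}\sum_{k\neq0}\frac1{\varepsilon(k)} .
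\end{equation}
The last term tends to $G|W|/\beta$ as $L\to\infty$.

We next show that $\Var(\bar X)\to0$. Put
$$
\eta_r=\max_{z\in I,\ c\in\{1,2\}}
\big|P^+_{r,I,t}(\si_{(0,z)}=c)-P^-_{r,I,t}(\si_{(0,z)}=c)\big| .
$$
By the choice of $t$, we have $\eta_r\to0$ as $r\to\infty$. Let $L\geq r+2$, and
let $x,x'\in{\mathbb T}\times I$ be at horizontal $\ell^\infty$ distance greater
than $r$. Consider the horizontal translate of $B_r$ centred on the column of $x$.
Fixing all sites of ${\mathbb T}\times I$ outside it to colour $1$ (resp.\ $2$)
produces a translate of $P^+_{r,I,t}$ (resp.\ $P^-_{r,I,t}$). By
Lemma~\ref{comp}, for $c,c'\in\{1,2\}$, both
$$
P_L^{\rm per}(\si_x=c)\qquad\mbox{and}\qquad
P_L^{\rm per}(\si_x=c\mid\si_{x'}=c')
$$
lie between the probabilities of $\{\si_x=c\}$ under these two translates. Hence
$|\Cov(s_x,s_{x'})|\leq2\eta_r$. It follows that
$$
\limsup_{L\to\infty}\Var(\bar X)\leq2|W|^2\eta_r
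$$
for every $r$, as required. The same comparison shows that
$P_L^{\rm per}(\si_{(y,z)}=c)\to\rho_c^N(z)$ for $c=1,2$.

Let $\nu_N$ be a subsequential limit of $P_L^{\rm per}$ as $L\to\infty$. It is
horizontally invariant and has profiles $\rho^N_1,\rho^N_2$. It satisfies (ii) on
$I_N$, by Lemma~\ref{sand} and \eqref{twoq}, and it satisfies (iii) for
$W\subseteq I_N$, by \eqref{pars}. It also satisfies the DLR equations at inverse
temperature $\beta$ for all finite sets of sites with heights in
$\{1-N,\ldots,N-1\}$. So any subsequential limit of $\nu_{N_k}$ is layered.
\end{proof}

\subsection{Behaviour at large heights}

Here is the use we make of property (iii).

\begin{lem}\label{top}
Let $\nu$ be layered, and let $\lambda=\lim_{z\to+\infty}m(z)$. Suppose either
that $\lambda>0$, or that $\lambda\geq0$ and $\beta>\beta_c$. Then $\lambda>0$,
$\lambda\geq\theta^0(\beta)$, and
$$
\lim_{z\to+\infty}\rho_c(z)=\pi_{\lambda,1}(c),\qquad c=1,2 .
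$$
Moreover, there is an ergodic Gibbs measure under which $\si_0$ has law
$\pi_{\lambda,1}$.
\end{lem}

For $q=2$ one could appeal to Bodineau's classification of the
translation-invariant Gibbs measures \cite{Bod}. For general $q$ the following
weaker fact is enough. It may well be known, and we include a proof. The point is
to exclude the coexistence of infinite clusters of different colours.

\begin{lem}\label{erg}
If $\kappa$ is an ergodic Gibbs measure, then the law of $\si_0$ under $\kappa$ is
$\pi_{\theta,c}$ for some colour $c$ and some $\theta\geq\theta^0(\beta)$.
\end{lem}

\begin{proof}
Sample $\si$ from $\kappa$, and open each edge whose ends agree with probability
$p=1-e^{-\beta}$, independently, to get a configuration $\om$. Write $\Pr$ for the
law of $(\si,\om)$. It is ergodic, being a factor of the product of an ergodic
measure and an i.i.d.\ measure. Put
$$
p_0=\frac{p}{p+q(1-p)} .
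$$
For a box $\Lambda$, let $\varphi_\Lambda$ be the free random-cluster measure on
the edges with both ends in $\Lambda$. Recall that under $\varphi_\Lambda$, given
the other edges, an edge is open with probability $p$ if its ends are already
connected, and with probability $p_0$ if they are not.

\begin{claim}\label{cl}
For every edge $e$, almost surely $\Pr(\om_e=1\mid\om_f,\ f\neq e)\geq p_0$.
\end{claim}

To prove this, let ${\cal A}$ be an event determined by finitely many $\om_f$ with
$f\neq e$. Choose a cube that contains $e$ and these edges. Let $\Lambda$ be a
cube tiled by $M=n^d$ disjoint translates of it, let $e_l$ and ${\cal A}_l$ be the
corresponding translates of $e$ and ${\cal A}$, and put
$$
Y=\sum_{l=1}^M\one_{{\cal A}_l}\,(p_0-\om_{e_l}).
$$
Under $\varphi_\Lambda$, given all edges other than $e_1,\ldots,e_M$, the
indicators $\one_{{\cal A}_l}$ are fixed, and the $\om_{e_l}$ stochastically
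dominate independent Bernoulli variables of mean $p_0$. By Hoeffding's lemma,
$\varphi_\Lambda(e^{hY})\leq e^{h^2M/8}$ for every $h>0$.

Let $\partial\Lambda$ be the set of edges with exactly one end in $\Lambda$. By the
DLR equations, the law of $\si_\Lambda$ has density at most
$e^{\beta|\partial\Lambda|}$ with respect to the free Potts measure on $\Lambda$.
So the law of $\om$ in $\Lambda$ has density at most $e^{\beta|\partial\Lambda|}$
with respect to $\varphi_\Lambda$. Jensen's inequality now gives
$$
hM\big(p_0\Pr({\cal A})-\Pr({\cal A},\ \om_e=1)\big)
=h\,\E Y\leq\log\E e^{hY}\leq\beta|\partial\Lambda|+h^2M/8 .
$$
Divide by $hM$, let $n\to\infty$, and then let $h\to0$. Since
$|\partial\Lambda|=o(M)$, we get $\Pr({\cal A},\ \om_e=1)\geq p_0\Pr({\cal A})$.
This proves the claim.

\medskip
By construction, the conditional probability in Claim~\ref{cl} is at most $p$. It
equals $p$ when the ends of $e$ are connected by other open edges, since they then
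have the same colour. This has two consequences.

First, $\om$ is translation invariant and has finite energy. By the theorem of
Burton and Keane \cite{BK}, it has at most one infinite cluster. By ergodicity, if
there is one, its colour is almost surely a constant $c$. By the DLR equations,
the colour of the cluster of the origin, given that this cluster is finite, is
uniform. So $\si_0$ has law $\pi_{\theta,c}$ with $\theta=\Pr(0\rar\infty)$
(where $c$ is arbitrary if $\theta=0$).

Second, given the other edges of a box $\Lambda$, an edge of $\Lambda$ is at least
as likely to be open under $\Pr$ as under $\varphi_\Lambda$. The latter probability
is increasing in the other edges. By Holley's theorem \cite[Theorem 4.8]{GHM},
$\om$ stochastically dominates $\varphi_\Lambda$ in $\Lambda$. Letting $\Lambda$
increase to $\Z^d$ gives $\theta\geq\theta^0(\beta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{top}]
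For $l\geq1$, let $\nu^l$ be the law of $(\si_{(y,z+l)})_{(y,z)\in\Z^d}$ under
$\nu$. Let $\bar\nu$ be a subsequential limit of the averages
$n^{-1}(\nu^1+\cdots+\nu^n)$. By (i), $\bar\nu$ is a translation-invariant Gibbs
measure. By (ii),
\begin{equation}\label{bar}
\bar\nu(\si_0=c)=\lim_{z\to+\infty}\rho_c(z)\quad(c=1,2),
\qquad\bar\nu(\si_0\in\{1,2\})\geq2/q .
\end{equation}
Let $W$ be a finite interval and $X=\sum_{z\in W}s_{(0,z)}$. Since
$\nu^l(X)\to\lambda|W|$, property (iii) gives
$$
\bar\nu(X)=\lambda|W|,\qquad\bar\nu(X^2)\leq\lambda^2|W|^2+G|W|/\beta .
$$

Write the ergodic decomposition of $\bar\nu$ as $\int\kappa\,\Pi(d\kappa)$. Almost
every $\kappa$ is a Gibbs measure \cite[Chapter 14]{Geo}. Since
$\kappa(X)=|W|\,\kappa(s_0)$, Jensen's inequality gives
$$
\int\big(\kappa(s_0)-\lambda\big)^2\,\Pi(d\kappa)
\leq\frac{\Var_{\bar\nu}(X)}{|W|^2}\leq\frac{G}{\beta|W|} .
$$
As $W$ is arbitrary, $\kappa(s_0)=\lambda$ for almost every $\kappa$.

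Let $\theta_\kappa$ and $c_\kappa$ be given by Lemma~\ref{erg}. Then $\kappa(s_0)$
equals $\theta_\kappa$ if $c_\kappa=1$, equals $-\theta_\kappa$ if $c_\kappa=2$,
and equals $0$ otherwise. Suppose that $\lambda=0$ and $\beta>\beta_c$. Then
$\theta_\kappa\geq\theta^0(\beta)>0$, so $c_\kappa\notin\{1,2\}$ and
$$
\kappa(\si_0\in\{1,2\})=2(1-\theta_\kappa)/q<2/q
$$
for almost every $\kappa$. This contradicts \eqref{bar}. Hence $\lambda>0$, and
for almost every $\kappa$ we have $c_\kappa=1$ and
$\lambda=\theta_\kappa\geq\theta^0(\beta)$. Together with \eqref{bar}, this proves
all the assertions.
\end{proof}

\section{Interfaces and the critical point}\label{Pf}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $L_0$ from Lemma~\ref{sand}. The boxes exhaust $\Z^d$, so $\mu$ is a Gibbs
measure. Apply Lemma~\ref{exist} to the sequence $N_k$, and let $\nu$ be the
resulting layered measure. By Lemma~\ref{sand}, for all $y$ and $z$,
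\begin{equation}\label{fin}
\begin{split}
\rho_1(z-1)&\leq\mu(\si_{(y,z)}=1)\leq\rho_1(z),\\
\rho_2(z)&\leq\mu(\si_{(y,z)}=2)\leq\rho_2(z-1).
\end{split}
\end{equation}
Each $P_{L,N}$, and hence $\mu$, is invariant under permutations of the colours
$3,\ldots,q$. It is also invariant under the reflection $z\mapsto1-z$ combined with
the interchange of colours $1$ and $2$. The second symmetry and \eqref{fin} give
$m(-\infty)=-m(+\infty)$. Since $m$ is nondecreasing, $\theta:=m(+\infty)\geq0$.

By Lemma~\ref{top}, $\theta\geq\theta^0(\beta)$ and
$\rho_c(z)\to\pi_{\theta,1}(c)$ as $z\to+\infty$, for $c=1,2$. By \eqref{fin} and
the first symmetry, the law of $\si_{(y,z)}$ under $\mu$ tends to $\pi_{\theta,1}$,
uniformly in $y$. The second symmetry gives the limit as $z\to-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
Let $\beta_n>\beta_c$ decrease to $\beta_c$. The preceding proof provides a layered
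measure $\nu_n$ at $\beta_n$ whose profile $m_n$ satisfies
$$
-m_n(-\infty)=m_n(+\infty)\geq\theta^0(\beta_n)\geq\theta^1(\beta_c).
$$
Fix $\lambda\in(0,\theta^1(\beta_c))$. After a vertical translation of $\nu_n$, we
may assume that $m_n(0)\leq\lambda\leq m_n(1)$. A subsequential limit $\nu$ is then
layered at $\beta_c$, and has $m(0)\leq\lambda\leq m(1)$.

If $m$ is nonconstant for some choice of $\lambda$, we have (a). Otherwise
$m\equiv\lambda$ for each $\lambda$, and Lemma~\ref{top} gives (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{count}]
Suppose that the Gibbs measure is not unique, and that there are only finitely many
extremal ones. Every Gibbs measure is a mixture of these. The vertical unit
translation permutes them, so some power of it fixes every Gibbs measure. This
contradicts Theorem~\ref{main} if $\beta>\beta_c$. So $\beta=\beta_c$ and
$\theta^1(\beta_c)>0$, and for the same reason alternative (a) of
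Theorem~\ref{crit} fails. But (b) gives infinitely many distinct ergodic Gibbs
measures. These are mutually singular, which is impossible for mixtures of
finitely many measures.
\end{proof}

\mn
{\bf Remark.}
The assumption $d\geq4$ entered only through $G<\infty$. Theorem~\ref{bhk} holds
for all real $q\geq1$, whereas our use of \eqref{IR} requires the spin
representation. We conjecture that the random-cluster form of Theorem~\ref{main}
(Remark 2 in Section~\ref{Intro}) holds for all real $q\geq1$ when $d\geq4$. We do
not know how to prove this even for ordinary percolation.

\end{document}
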